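\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Poisson statistics and localization for heavy-tailed\\ Euclidean matrices with tail index below one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the matrix $(f(x-y))$ with zero diagonal, indexed by the points of a Poisson process in a large cube of $\R^d$, where $f$ is homogeneous of degree $-s$. Its entries are dependent and heavy-tailed with index $\alpha=d/s$, and L\'evy matrices are its mean-field approximation. For every $\alpha<1$ we prove that the local eigenvalue statistics are Poisson, from the extreme eigenvalues down to every sufficiently large fixed energy. This range contains a positive fraction of the spectrum. In the same range the eigenvectors are localized, and the infinite matrix has pure point spectrum and is dynamically localized.
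\end{abstract}

\section{Introduction}

The largest eigenvalue of a Wigner matrix with standardized entry $X$ has Tracy--Widom fluctuations exactly when $x^4\PP(|X|>x)\to0$ \cite{LY}. If the tail is regularly varying with index $\alpha<4$, the top eigenvalues instead follow the largest entries and form a Poisson process, as shown by Soshnikov \cite{Sos} and by Auffinger, Ben Arous and P\'ech\'e \cite{ABP}. Basrak, Cho, Heiny and Jung \cite{BCHJ} asked what becomes of this picture under dependence, and found a Poisson cluster limit for $m$-dependent entries. These theorems describe a bounded number of eigenvalues. The perturbation bounds behind them have errors far above the eigenvalue spacing once one moves a positive fraction of the way into the spectrum.

Much more is expected when $\alpha<1$. The prediction of Cizeau and Bouchaud \cite{CB}, as revised in \cite{TBT}, is that localization and Poisson statistics extend from the top of the spectrum to a finite energy. For independent entries (L\'evy matrices), partial localization at large energies was proved for $\alpha<2/3$ in \cite{BG13}, and a resolvent criterion for localization was verified for all $\alpha<1$ in \cite{ABL}. Poisson statistics at a fixed energy are listed as an open problem in \cite{BG17}. For $1<\alpha<2$ the statistics are those of the GOE \cite{ALY}.

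In the physical problem that motivated \cite{CB}, the entries are not independent. They are power-law couplings $f(x-y)$ between randomly placed particles, and the heavy tail comes from close pairs. Such arrays are Euclidean random matrices \cite{MPZ}. Power-law hopping between random sites appears already in Anderson's paper \cite{And}, which predicts localization at low density when the couplings decay faster than $|x|^{-d}$. For lattice models with an independent random potential, localization in this range of decay is due to Aizenman and Molchanov \cite{AM}; see \cite{JS} for recent refinements. Their proof, like Minami's proof of Poisson statistics for the Anderson model \cite{Min}, averages over diagonal entries.

When the positions are the only source of disorder there is no diagonal entry to average. Limiting spectral measures of Euclidean matrices with bounded kernels are studied in \cite{Bor}. Localization and level statistics for power-law kernels have been investigated numerically and by non-rigorous renormalization \cite{SWB,DKSS,KK}. The closest theorems we know concern continuum Schr\"odinger operators: localization at the bottom of the spectrum for Poisson potentials \cite{GHK} and random displacements \cite{KLNS}, and Poisson statistics for alloy potentials \cite{DE}.

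\subsection{Model and notation}

Fix $d\ge1$ and $s>d$. Let $f:\R^d\setminus\{0\}\to\R$ be even, of class $C^2$, not identically zero, and homogeneous:
\[
f(ax)=a^{-s}f(x),\qquad a>0 .
\]
It may vanish or change sign. Let $\Pi$ be a Poisson process of intensity one on $\R^d$, let $\Lambda$ be a cube of volume $n$ with sides parallel to the axes, and put $\omega=\Pi\cap\Lambda$. We consider
\begin{equation}\label{eq:H}
H=H_\Lambda=\big(f(x-y)\one_{\{x\ne y\}}\big)_{x,y\in\omega}.
\end{equation}
The same formula on $\Pi$ defines $H_\infty$. Set
\[
\alpha=d/s\in(0,1),\qquad v=\mathrm{Leb}\{|f|>1\}\in(0,\infty).
\]
For independent uniform points $X,X'$ of $\Lambda$ we have $\PP(|f(X-X')|>x)\sim vx^{-\alpha}/n$ as $x\to\infty$. This is the tail of a normalized L\'evy matrix. However, the roughly $n^2$ entries of $H$ are functions of about $dn$ random variables.

The eigenvalues of $H$ are denoted by $\lambda_j$, and $(\psi_j)$ is a measurably chosen real orthonormal eigenbasis. We write $G=(H-E)^{-1}$ for real $E$. On $\R^d$, $|x|$ is the maximum norm and $\jb x=1+|x|$. Further, $(\cdot,\cdot)$ is the inner product, $e_x$ is a coordinate vector, $\|\cdot\|$ is the $\ell^2$ or spectral norm, and $\|u\|_Q=\|u\one_Q\|$.

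\subsection{Objective and structure of this paper}

Our results can be summarized as follows.
\begin{quote}
\emph{For every $\alpha<1$, beyond an energy that does not depend on $n$, the eigenvectors of $H$ are localized and its eigenvalues are locally Poisson.}
\end{quote}
To our knowledge neither statement was known for \eqref{eq:H}, for any $s$. The condition $\alpha<1$ is Anderson's threshold, and it is exactly the condition for the rows of $H_\infty$ to be summable. We make no claim about $\alpha\ge1$, about small energies, or about matrices with independent entries.

Section~\ref{sec:back} collects the facts about Poisson configurations that we need. Section~\ref{sec:res} states the theorems and gives examples. The proofs are in Sections~\ref{sec:loc} and~\ref{sec:poi}.

The strategy is to replace the missing potential by homogeneity. Dilating all points multiplies every eigenvalue by the same factor. Dilating the points of one cube need not move the eigenvalues monotonically, but it does move those whose eigenvectors have a peak in that cube. A deterministic inequality bounds an arbitrary vector by its peaks, so no other part of a vector has to be estimated probabilistically. For the eigenvalue statistics we show that inserting a point adds at most one eigenvalue to a microscopic window and leaves the others in place.

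\section{Background: dilute Poisson configurations}\label{sec:back}

In the proofs $\Pi$ has a general intensity $\kappa\le1$. Dilating space by $a$ replaces $\kappa$ by $a^{-d}\kappa$ and $H$ by $a^{-s}H$. We use the Mecke formula \cite[Chapter 4]{LP}: for measurable $g\ge0$,
\[
\EE\sum_{y\in\omega}g(y,\omega\setminus\{y\})=\kappa\int_\Lambda\EE\, g(y,\omega)\,dy .
\]

Our aim here is to build cutoff functions that vary only where the configuration is sparse. In this section $\omega$ is $\Pi\cap\Lambda$ or $\Pi$, and $N(Q)=|\omega\cap Q|$. A \emph{cell} is a cube $q+[-\frac12,\frac12)^d$ with $q\in\Z^d$, and $[x]$ is the centre of the cell containing $x$. Put $Q(q,\ell)=\{x:|[x]-q|\le\ell\}$. A \emph{scale} is a number $r\in\{1,8,8^2,\dots\}$.

Fix $c\in\Z^d$ and a scale $r$, and write $Q_\ell=Q(c,\ell)$. Call $q\in\Z^d$ \emph{free} if $N(Q(q,\ell)\cap Q_{8r})<\ell^d$ for every integer $\ell\ge1$. A path is a sequence $q_0,\dots,q_k$ in $\Z^d$ with $|q_i-q_{i-1}|=1$. Let $T(q)$ be the least number of free sites among $q_1,\dots,q_k$, over all paths from a site of $Q_r$ to $q$. Define
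\[
\chi(x)=\chi_{c,r}(x)=\big(1-T([x])/r\big)_+ .
\]
We call $r$ \emph{good} at $c$ if $N(Q_{8r})\le r^d$ and $\chi=0$ outside $Q_{3r}$, and \emph{bad} otherwise. Both this property and $\chi$ depend only on the numbers of points in the cells of $Q_{8r}$. Note that $\chi=1$ on $Q_r$. For vectors on $\omega$ we introduce the norm
\[
\tn u=\tn u_{c,r}=\|u\|_{Q_{8r}}+r^{d/2}\sum_{x\notin Q_{8r}}|x-c|^{-s}|u(x)|,
\]
and we denote its dual norm by $\tn\cdot_*$.

\begin{lemma}\label{lem:good}
There are $\kappa_0\in(0,1)$ and $c_0>0$ such that $\PP(r\text{ is bad at }c)\le\kappa^{c_0r}$ for $\kappa\le\kappa_0$. If $r$ is good at $c$, the following hold.
\begin{enumerate}
\item[(a)] If $x,y\in\omega$ and $\chi(x)\ne\chi(y)$, then $|x-y|\ge1$ and $|\chi(x)-\chi(y)|\le2|x-y|/r$.
\item[(b)] For $x\in\omega\cap Q_{8r}$, at most $(2\ell)^d$ points $y\in\omega\cap Q_{8r}$ have $\chi(y)\ne\chi(x)$ and $|[x]-[y]|\le\ell$.
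\item[(c)] $\sum_{\chi(x)\ne\chi(y)}|x-y|^{-s}|u(x)||u'(y)|\le C\tn u\,\tn{u'}$ for all vectors $u,u'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Poisson variable of mean $\mu$ is at least $k$ with probability at most $(e\mu/k)^k$. Hence $\PP(N(Q_{8r})>r^d)\le(C\kappa)^{r^d}$, and $\PP(N(Q(q,\ell))\ge\ell^d)\le p^{\ell^d}$ with $p=e3^d\kappa$.

Suppose that $\chi\ne0$ somewhere outside $Q_{3r}$. Then some self-avoiding path of $2r$ steps starting in $Q_r$ has at least $r$ non-free sites among $q_1,\dots,q_{2r}$. There are at most $C^r$ such paths. Each non-free site $q$ has a radius $\ell_q$ with $N(Q(q,\ell_q))\ge\ell_q^d$. Select disjoint cubes among these greedily, largest first. Each of these non-free sites is within $2\ell_q$ of a selected $q$, so the selected radii satisfy $\sum\ell_q^d\ge5^{-d}r$. By independence and a union bound over paths, selected sites and radii, the probability is at most
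\[
C^r\,p^{5^{-d}r/2}\Big(1+\sum_{\ell\ge1}p^{\ell/2}\Big)^{2r}.
\]
This proves the first claim.

Let $x,y\in\omega\cap Q_{8r}$ with $\chi(x)\ne\chi(y)$, and put $\ell=|[x]-[y]|$. A shortest path between $[x]$ and $[y]$ contains a free site $q$. Since $x\notin Q(q,1)$, we get $\ell\ge2$, so $|x-y|\ge\ell/2\ge1$. As $T$ is $1$-Lipschitz, (a) follows for these pairs. Also $Q([x],\ell)\subset Q(q,2\ell)$, and applying this to the farthest admissible $y$ gives (b). By (b), these pairs form a matrix with bounded row sums in (c), and the Schur test applies.

In the remaining pairs one point, say $x$, lies in $Q_{3r}$ and the other lies outside $Q_{8r}$. Then $|x-y|\ge|y-c|/2\ge4r$, which gives (a). Together with $\sum_{x\in Q_{3r}}|u(x)|\le r^{d/2}\|u\|_{Q_{8r}}$ it also gives (c).
\end{proof}

For $\kappa\le\kappa_0$ let $r_*(c)$ be the smallest scale from which on all scales are good at $c$. It is almost surely finite. Summing over scales gives
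\begin{equation}\label{eq:far}
\sum_{x\in\omega\setminus Q(c,8r_*(c))}|x-c|^{-s}\le C .
\end{equation}

\section{Results for heavy-tailed Euclidean matrices}\label{sec:res}

\subsection{Localization of eigenvectors}

In the statements the intensity is one, and constants depend only on $d$, $f$ and, where it appears, $\gamma$.

\begin{theorem}\label{thm:loc}
Let $0<\gamma<s-d$. There are $E_0,C<\infty$ such that, for all $n\ge1$ and all Borel sets $I\subset\{|E|>E_0\}$,
\begin{equation}\label{eq:main}
\EE\sum_{j:\lambda_j\in I}\ \sum_{x,y\in\omega}\jb{x-y}^\gamma|\psi_j(x)\psi_j(y)|\le Cn\int_I|E|^{-1-\alpha}\,dE .
\end{equation}
Almost surely $H_\infty$ is essentially self-adjoint on the finitely supported vectors and has pure point spectrum in $\{|E|>E_0\}$. Moreover,
\begin{equation}\label{eq:dyn}
\EE\sum_{x\in\Pi\cap[0,1)^d}\ \sum_{y\in\Pi}\jb{x-y}^\gamma\sup_g|g(H_\infty)(x,y)|<\infty,
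\end{equation}
where the supremum is over Borel functions with $|g|\le\one_{\{|E|>E_0\}}$.
\end{theorem}

By Markov's inequality, the expected number of eigenvectors with $\lambda_j\in I$ that have $\ell^2$ mass at least $\eta$ outside every ball of radius $R$ is at most $\eta^{-1}R^{-\gamma}$ times the right side of \eqref{eq:main}. The choice $g(E)=e^{i\tau E}\one_{\{|E|>E_0\}}$ in \eqref{eq:dyn} gives dynamical localization. At intensity $\kappa$ the threshold becomes $\kappa^{1/\alpha}E_0$, so every nonzero energy is localized at sufficiently low density.

\subsubsection{Elements of the proof of Theorem \ref{thm:loc}}

We estimate fractional moments of $G$, following \cite{AM}, and we resample a region as in \cite{AENSS}. Differentiating along a vector field in the random parameters goes back to Klopp \cite{Klo}. The fractional moment method normally starts from a bound on $G$ that is uniform in the environment of a bounded region. We have no such bound, and two deterministic lemmas take its place. Lemma~\ref{lem:peaks} controls any vector by its peaks. Lemma~\ref{lem:cross} bounds the number of transversal zeros of a matrix family that need not be monotone.

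\subsection{Local eigenvalue statistics}

Point processes on $\R$ are equipped with the vague topology.

\begin{theorem}\label{thm:poi}
There is $E_0<\infty$ such that the following hold as $n\to\infty$.
\begin{enumerate}
\item[(i)] For every $E$ with $|E|>E_0$ there is $\rho(E)\in(0,\infty)$ such that $\sum_j\delta_{n(\lambda_j-E)}$ converges in distribution to a Poisson process of intensity $\rho(E)$.
\item[(ii)] If $|E_n|\to\infty$ and $|E_n|=o(n^{1/\alpha})$, then $\sum_j\delta_{n|E_n|^{-1-\alpha}(\lambda_j-E_n)}$ converges in distribution to a Poisson process of intensity $\alpha v/2$.
\end{enumerate}
The intensity measures converge vaguely as well.
\end{theorem}

\begin{corollary}
For continuous $g$ with compact support in $\{|E|>E_0\}$ we have $n^{-1}\EE\sum_jg(\lambda_j)\to\int g\rho$. Moreover, $\rho(E)\sim\frac12\alpha v|E|^{-1-\alpha}$ as $|E|\to\infty$.
\end{corollary}

\begin{proof}
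Integrate the convergence of the intensity measures in (i) against $g(E)\,dE$, using \eqref{eq:main} for domination. For the second claim, let $|E_k|\to\infty$ and compare (i) with (ii) along volumes $n_k$ that grow sufficiently fast.
\end{proof}

\begin{remark}
At the remaining scale $n^{1/\alpha}$ the truncation argument of \cite{BCHJ} applies. The pairs with $|f(x-y)|>\vep n^{1/\alpha}$ are disjoint with high probability, and they obey the Poisson limit theorem for close pairs \cite{SB}. The rest of the matrix has expected squared Frobenius norm at most $C\vep^{2-\alpha}n^{2/\alpha}$. By Weyl's inequality the positive points $n^{-1/\alpha}\lambda_j$ converge to a Poisson process of intensity $\frac12\alpha vx^{-1-\alpha}dx$. Theorem~\ref{thm:poi} continues this Fr\'echet regime to ranks proportional to $n$.
\end{remark}

\subsection{Examples of Euclidean ensembles}

\noindent\textbf{Power-law hopping on the line.}
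For $d=1$ and $f(x)=|x|^{-s}$ we obtain the Euclidean model simulated in \cite{DKSS}. The theorems hold for all $s>1$, with $v=2$.

\smallskip
\noindent\textbf{Van der Waals couplings.}
For $d=3$ and $f(x)=\|x\|^{-6}$ we have $\alpha=1/2$ and $\rho(E)\sim\frac\pi3|E|^{-3/2}$.

\smallskip
\noindent\textbf{Dipoles in a plane.}
Let $d=2$ and $f(x)=\|x\|^{-3}-3(p,x)^2\|x\|^{-5}$, where $p$ is the projection of the common dipole direction on the plane. Here $\alpha=2/3$, and $f$ changes sign if $\|p\|^2>1/3$.

\section{Proof of Theorem \ref{thm:loc}}\label{sec:loc}

Replacing $f$ by $-f$ if necessary, we consider only positive energies. Unless stated otherwise, in this section $\kappa\le\kappa_0$ and $\Lambda$ is a union of cells. Fix $t\in(0,1)$ with
\[
st>d+\gamma .
\]
The letter $A$ denotes exponents that depend only on $d$ and $s$ and may increase from line to line. We first fix $B\ge d$ that exceeds the final value of $A$ by at least one. Then we fix a small $\vep$ in Lemma~\ref{lem:peaks}, and finally a large energy $E_1$. Constants $C$ may depend on $B$ and $\vep$, but not on $\kappa,\Lambda,c,r$ or $E$.

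\subsection{A vector is controlled by its peaks}

A vector $u$ on $\omega$ has a \emph{peak} at $(c,r)$ if
\[
r\ge r_*(c)\qquad\text{and}\qquad\|u\|_{Q(c,r)}>\vep\tn u_{c,r}.
\]
Put $m_{c,r}(u)=\|u\|_{Q(c,r)}$ in that case, and $m_{c,r}(u)=0$ otherwise.

Let $R_{c,r}\le r$ be the smallest scale such that all scales in $[R_{c,r},r)$ are good at $c$, and set
\[
\pi_{c,r}=r^{-B}R_{c,r}^{B+s}.
\]
This weight depends only on $\omega\cap Q(c,r)$, and $R_{c,r}=r_*(c)$ when $r\ge r_*(c)$. If $r_1$ is a fixed scale with $c_0r_1\ge8$, Lemma~\ref{lem:good} gives $\EE[R_{c,r}^{2(B+s)};R_{c,r}>r_1]\le C\kappa^4$. Splitting at $r_1$ and using Cauchy--Schwarz, we obtain for every cell $\Delta$
\begin{equation}\label{eq:pi}
\EE\pi_{c,r}\le Cr^{-B},\qquad \EE[\pi_{c,r}N(\Delta)]\le C\kappa r^{-B},\qquad
\EE[\pi_{c,r};N(Q_{8r})\ge2]\le C\kappa^2r^{2d-B}.
\end{equation}
Sums over $(c,r)$ run over $c\in\Lambda\cap\Z^d$ and all scales $r$.

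\begin{lemma}\label{lem:peaks}
If $\vep$ is small enough, then for all vectors $u$ on $\omega$, all $p\in[t,2]$ and all $z\in\R^d$,
\[
\sum_x\jb{x-z}^\gamma|u(x)|^p\le C\sum_{c,r}\jb{c-z}^\gamma\pi_{c,r}\,m_{c,r}(u)^p .
\]
\end{lemma}

\begin{proof}
Take $\vep^t\le8^{-B}$, so that $8^{d/2}\vep\le1/2$. The constants in this proof do not depend on $\vep$. Fix $c$, write $r_*=r_*(c)$, and put
\[
U(c)=\sum_{x\notin Q(c,8r_*)}|x-c|^{-s}|u(x)| .
\]
If there is no peak at a scale $r\ge r_*$, then $\|u\|_{Q_r}\le\vep\|u\|_{Q_{8r}}+\vep r^{d/2}U(c)$. Iterate this from $r_*$ up to the first peak, or indefinitely if there is none. This gives
\begin{equation}\label{eq:iter}
\|u\|_{Q(c,r_*)}\le\sup_{j\ge0}\vep^jm_{c,8^jr_*}(u)+2\vep r_*^{d/2}U(c).
\end{equation}
We also have $U(c)^p\le C\sum_{x\notin Q(c,8r_*)}|x-c|^{-st}|u(x)|^p$. For $p\le1$ this is subadditivity, and for $p>1$ it follows from H\"older's inequality and \eqref{eq:far}.

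Go through the centres of the occupied cells in order of decreasing $r_*$. Select $c$ unless it lies in a cube $Q(c',r_*(c'))$ selected before. The selected cubes $Q^i=Q(c_i,r_i)$, where $r_i=r_*(c_i)$, cover $\omega$. Since $|c_i-c_j|>\max(r_i,r_j)$, the cubes $\{|x-c_i|\le r_i/2\}$ are disjoint. Comparison with an integral therefore gives, for every $x$,
\begin{equation}\label{eq:pack}
\sum_{i:\,x\notin Q(c_i,8r_i)}r_i^d\,|x-c_i|^{\gamma-st}\le C .
\end{equation}

Let $W_i=\sup_{y\in Q^i}\jb{y-z}^\gamma$. Because $N(Q^i)\le r_i^d$, the sum to be estimated is at most
\[
\sum_iW_i\,r_i^{d-dp/2}\|u\|_{Q^i}^p .
\]
Insert \eqref{eq:iter}. For its first term use $W_i\le Cr_i^\gamma\jb{c_i-z}^\gamma$ and $r_i^{d+\gamma}\vep^{jp}\le\pi_{c_i,8^jr_i}$. This produces the right side of the lemma. For the second term use $W_i\le C\jb{x-z}^\gamma|x-c_i|^\gamma$, valid for $x\notin Q(c_i,8r_i)$, and then \eqref{eq:pack}. This produces $C\vep^t$ times the left side, which is absorbed when $\vep$ is small.
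\end{proof}

\subsection{Averaging over local dilations}

\begin{lemma}\label{lem:cross}
Let $M(\tau)$ be a $C^2$ family of real symmetric matrices on an interval of length at most one, and let $\tn\cdot$ be any norm. Assume that $\operatorname{rank}M'(\tau)\le k$ and $|(u,M''(\tau)u')|\le K\tn u\,\tn{u'}$. For $\beta>0$ and $\delta\ge0$, let $\mathcal S$ be the set of $\tau$ for which some $h$ satisfies
\[
\tn h=1,\qquad|(h,M'(\tau)h)|\ge\beta,\qquad\tn{M(\tau)h}_*\le\delta .
\]
Then $\mathcal S$ is covered by at most $k(1+4kK/\beta)$ closed intervals of length $16k\delta/\beta$.
\end{lemma}

\begin{proof}
Divide the interval into at most $1+4kK/\beta$ pieces of length at most $\beta/(4kK)$. Suppose that one piece contains points $\tau_0,\dots,\tau_k$ of $\mathcal S$ at mutual distances greater than $8k\delta/\beta$, with vectors $h_0,\dots,h_k$. By symmetry,
\[
|(h_i,(M(\tau_i)-M(\tau_j))h_j)|\le2\delta .
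\]
Dividing by $|\tau_i-\tau_j|$ gives $|(h_i,M'(\tau_0)h_j)|\le\beta/(2k)$ for $i\ne j$. On the other hand, $|(h_i,M'(\tau_0)h_i)|\ge3\beta/4$. The matrix $((h_i,M'(\tau_0)h_j))_{i,j}$ is thus strictly diagonally dominant and has rank $k+1$, which is impossible. So a maximal separated subset of $\mathcal S$ in each piece has at most $k$ points.
\end{proof}

Fix $(c,r)$ and write $m=m_{c,r}$. Let $\cF$ be generated by $\omega\setminus Q_{8r}$ and by the numbers of points in all cells. The event $\{r\ge r_*(c)\}$ belongs to $\cF$.

\begin{proposition}\label{prop:av}
If $E_1$ is large enough, the following hold on $\{r\ge r_*(c)\}$.
\begin{enumerate}
\item[(a)] Let $E\ge E_1$ and $\delta>0$. Let $\mathcal E(\delta)$ be the event that some $h\ne0$ satisfies $\|h\|_{Q_r}\ge\frac\vep2\tn h$ and $\tn{(H-E)h}_*\le\delta\tn h$. Then $\PP(\mathcal E(\delta)\mid\cF)\le Cr^A\delta/E$.
\item[(b)] If $g:\R\to[0,\infty]$ is measurable and vanishes below $E_1$, then
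\[
\EE\Big[\sum_jm(\psi_j)^2g(\lambda_j)\Bigm|\cF\Big]\le Cr^A\one_{\{N(Q_{8r})\ge2\}}\int g(E)\,\frac{dE}E .
\]
If the expectation is restricted to the event that two points of $\omega\cap Q_{8r}$ are at distance less than $\eta\le1$, the bound holds with an extra factor $\eta^d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $\cF$, the labelled points of $Q_{8r}$ are uniformly distributed on a product $\Omega$ of at most $r^d$ cells. As functions of the labels, $\chi$ and $\tn\cdot$ are the same throughout $\Omega$. Keeping these values of $\chi$, define a flow $\Phi_\tau$ by
\[
x(\tau)=c+e^{\tau\chi(x)}(x-c).
\]
Each point moves along a ray and the cells are convex. Hence the set of $\tau\in[-1,0]$ at which a given orbit lies in $\Omega$ is an interval $J$.

\emph{Step 1: estimates along an orbit.} For $\tau\in J$ set
\[
M(\tau)=\Theta(\tau)(H(\tau)-E)\Theta(\tau),\qquad\Theta(\tau)=\operatorname{diag}\big(e^{s\tau\chi(x)/2}\big).
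\]
The diagonal entries of $M$ are $-Ee^{s\tau\chi(x)}$. An off-diagonal entry with $\chi(x)=\chi(y)$ is constant in $\tau$ by homogeneity, however large it is. If $\chi(x)>\chi(y)$, then $x\in Q_{3r}$. For $i=1,2$ the $i$th derivative of $x-y$, in terms of the current positions, is
\[
\big(\chi(x)^i-\chi(y)^i\big)(x-c)+\chi(y)^i(x-y).
\]
By Lemma~\ref{lem:good}(a) this is $O(|x-y|)$. So the first two derivatives of the entry are $O(|x-y|^{-s})$.

Lemma~\ref{lem:good}(c) now shows that the hypotheses of Lemma~\ref{lem:cross} hold with $k=2r^d$ and $K=CE$. It also shows that, for $\|h\|_{Q_r}\ge\frac\vep2\tn h$ and $E\ge E_1$,
\begin{equation}\label{eq:vir}
(\Theta^{-1}h,M'\Theta^{-1}h)=-sE\|\chi^{1/2}h\|^2+O(\tn h^2)\le-\tfrac12sE\|h\|_{Q_r}^2 .
\end{equation}
The matrices $\Theta^{\pm1}$ are bounded in $\tn\cdot$ and in its dual. Lemma~\ref{lem:cross} with $\beta=E/C$ therefore covers the times at which $\mathcal E(\delta)$ holds by $Cr^{2d}$ intervals of length $Cr^d\delta/E$. This includes the case $\delta=0$.

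If $H\psi=\lambda\psi$ with $\lambda\ge E_1$ and $\psi$ has a peak at $(c,r)$, then \eqref{eq:vir} with $E=\lambda$ reads
\begin{equation}\label{eq:speed}
(\psi,H'\psi)\le-\tfrac12s\lambda\,m(\psi)^2 .
\end{equation}
The ordered eigenvalues are locally Lipschitz in $\tau$, so at almost every $\tau$ they are all differentiable. At such a time equal eigenvalues have equal derivatives, since their difference has an extremum. By first-order perturbation theory, the compression of $H'$ to the eigenspace of $\lambda_j$ is then $\lambda_j'$ times the identity. If $\psi_j$ has a peak and $\lambda_j\ge E_1$, then $|\lambda_j'|\ge\frac12s\lambda_jm(\psi_j)^2>0$, and the multiplicity is at most $\operatorname{rank}H'\le2r^d$. By the case $\delta=0$, each level $E\ge E_1$ is attained by at most $Cr^{3d}$ such pairs $(\tau,j)$. The area formula yields
\[
\int_J\sum_jm(\psi_j)^2g(\lambda_j)\,d\tau\le Cr^{3d}\int g(E)\,\frac{dE}E .
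\]

\emph{Step 2: integration over orbits.} Let $Z\ge0$ be a function that vanishes outside $\Omega$, and put $\tau_0=r^{-d-1}$. The Jacobian of $\Phi_\tau$ is at least one for $\tau\ge0$, so
\[
\int_\Omega Z\le\frac1{\tau_0}\int_{\Omega^+}\int_0^{\tau_0}Z(\Phi_{-\tau}\mathbf x)\,d\tau\,d\mathbf x .
\]
Here $\Omega^+$ is obtained by enlarging each cell by $Cr\tau_0$. Its volume is at most $(1+Cr^{-d})^{dr^d}\le C$. Together with Step 1 this proves (a), and (b) without the indicator.

Two points at distance less than $\eta\le1$ have the same value of $\chi$, so they remain within $e\eta$ of each other under the flow. Under this restriction we may replace $\Omega^+$ by a subset of volume $Cr^{2d}\eta^d$.

Finally, suppose that $Q_{8r}$ contains a single point $x$ and that the eigenvector $\psi$ has a peak. Then $x\in Q_r$, and the eigenvalue equation gives $\lambda|\psi(x)|\le C\tn\psi<C\vep^{-1}|\psi(x)|$. This is impossible for $\lambda\ge E_1$.
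\end{proof}

\subsection{Resampling}

Let $\hat\omega$ be obtained from $\omega$ by replacing the points in $Q_{8r}\cap\Lambda$ by an independent Poisson sample. Let $\hat H$ and $\hat G$ be its matrix and resolvent. Then $\hat\omega$ has the law of $\omega$ and is independent of $\omega\cap Q_{8r}$, hence of $\pi_{c,r}$. Proposition~\ref{prop:av} remains true if we also condition on $\hat\omega$.

Work on $\{r\ge r_*(c)\}$ and put $S=\{\chi_{c,64r}>0\}$. This is an $\cF$-measurable union of cells with $Q_{64r}\subset S\subset Q_{192r}$ and $N(S)\le Cr^d$. The two configurations agree outside $S$. If $x\in(\omega\cup\hat\omega)\cap S$ and $y\in\omega\setminus S$, then $|x-y|\ge1$, by Lemma~\ref{lem:good}(a) or because $x\in Q_{8r}$. Hence
\[
|f(x-y)|\le Cr^{2s}\jb{x-c}^{-s}\jb{y-c}^{-s}.
\]
Write $[u]_c=\sum_x\jb{x-c}^{-s}|u(x)|$. For a vector $u$ on $\hat\omega$, regard $u\one_{S^c}$ as a vector on $\omega$. The last bound gives
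\begin{equation}\label{eq:res}
\Big|\big((H-E)(u\one_{S^c})-\one_{S^c}(\hat H-E)u\big)(x)\Big|\le Cr^{2s}\jb{x-c}^{-s}[u]_c,\qquad x\in\omega .
\end{equation}
The same holds with the two configurations exchanged. For vectors on $\omega$ we also have
\begin{equation}\label{eq:norms}
[u]_c\le r^{d/2}\tn u,\qquad\tn{\jb{\cdot-c}^{-s}}_*\le r^{d/2},\qquad\tn{u\one_{S^c}}\le Cr^{d/2}[u\one_{S^c}]_c .
\end{equation}

\subsection{The finite-volume estimates}

For $y\in\omega$ and a vector $\psi$ define
\[
V_y=\sum_{z\ne y}|y-z|^{-s},\qquad F_y(\psi)=2\psi(y)\sum_{z\ne y}\nabla f(y-z)\psi(z).
\]
Thus $F_y(\psi)$ is the gradient of $(\psi,H\psi)$ with respect to the position of $y$. Call $y$ \emph{$\delta$-regular} for a unit vector $\psi$ if $V_y\le1/\delta$ and $|F_y(\psi)|\ge\delta$. This notion is needed for Theorem~\ref{thm:poi}.

\begin{proposition}\label{prop:est}
There are $E_0,C$ and a function $\epsilon(\delta)$, tending to zero as $\delta\to0$, with the following property. Let $\kappa\le1$, let $\Lambda$ be any cube of side at least one, and let $\Delta$ be a unit cube. Every $E\ge E_0$ is almost surely not an eigenvalue, and
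\begin{equation}\label{eq:FM}
\EE\sum_{x\in\omega\cap\Delta}\sum_y\jb{x-y}^\gamma|G(x,y)|^t\le C\kappa E^{-t}.
\end{equation}
For Borel sets $I\subset[E_0,\infty)$,
\begin{align}
\EE\sum_{\lambda_j\in I}\sum_{x,y}\jb{x-y}^\gamma|\psi_j(x)\psi_j(y)|&\le C\kappa^2|\Lambda|\int_I\frac{dE}E,\label{eq:EC}\\
\EE\,\#\{j:\lambda_j\in I,\ \psi_j\text{ has no $\delta$-regular point}\}&\le\epsilon(\delta)\,\kappa^2|\Lambda|\int_I\frac{dE}E .\label{eq:RP}
\end{align}
\end{proposition}

\begin{proof}
A dilation by a suitable factor in $[\kappa_0^{-1/d},2\kappa_0^{-1/d}]$, followed by a translation, makes $\kappa\le\kappa_0$ and turns $\Lambda$ into a union of cells. It changes all the quantities above by bounded factors. We may therefore work under the standing assumptions, with energies at least $E_1$ and with $\Delta$ the cell centred at $q$.

\emph{Proof of \eqref{eq:FM}.} Denote the left side by $\Xi(E)$. Since $|G(x,y)|^t\le\sum_j|\lambda_j-E|^{-t}$ is locally integrable in $E$, almost every $E$ is almost surely not an eigenvalue and has $\Xi(E)<\infty$. Fix such an $E\ge E_1$. Let $x\in\omega\cap\Delta$ and $u=Ge_x$. We estimate $m(u)=m_{c,r}(u)$ on $\{r\ge r_*(c)\}$.

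Suppose first that $\Delta\subset S$. Then $\tn{(H-E)u}_*=\tn{e_x}_*\le b$ with $b=Cr^A$. For every $T>0$, the inequality $m(u)>Tb$ implies $\mathcal E(1/T)$, with $h=u$. As $t<1$, Proposition~\ref{prop:av}(a) gives
\begin{equation}\label{eq:near}
\EE[m(u)^t\mid\cF]\le Cr^AE^{-t}.
\end{equation}

Suppose next that $\Delta\cap S=\emptyset$. Put $\hat u=\hat Ge_x$ and $h=u-\hat u\one_{S^c}$. By \eqref{eq:res} and \eqref{eq:norms}, both $\tn{(H-E)h}_*$ and $\tn{\hat u\one_{S^c}}$ are at most $b=Cr^A[\hat u]_c$. If $m(u)>Tb$ with $T\ge1$, then $\|h\|_{Q_r}=m(u)$ and $\tn h\le2m(u)/\vep$. So $\mathcal E(1/T)$ occurs.

Moreover, any peak of $u$ at $(c,r)$ implies $\mathcal E(C)$. To see this, note that $(H-E)\chi u=[H,\chi]u$, because $\chi(x)=0$. By Lemma~\ref{lem:good}(c) this vector has dual norm at most $C\tn u$, while $\tn{\chi u}\le\tn u<\|\chi u\|_{Q_r}/\vep$. Combining the two observations,
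\[
\PP(m(u)>Tb\mid\cF,\hat\omega)\le Cr^AE^{-1}\min(1,1/T),\qquad T>0 .
\]
Consequently
\begin{equation}\label{eq:away}
\EE[m(u)^t\mid\cF,\hat\omega]\le Cr^AE^{-1}\sum_{y\in\hat\omega}\jb{y-c}^{-st}|\hat G(x,y)|^t .
\end{equation}

Apply Lemma~\ref{lem:peaks} with $p=t$ and $z=q$, sum over $x$, and take expectations. In case \eqref{eq:near} we have $|c-q|\le192r$, and we use the second bound in \eqref{eq:pi}. In case \eqref{eq:away} we have $\omega\cap\Delta=\hat\omega\cap\Delta$. There we use the independence of $\pi_{c,r}$ and $\hat\omega$, the first bound in \eqref{eq:pi}, and $\sum_c\jb{c-q}^\gamma\jb{y-c}^{-st}\le C\jb{y-q}^\gamma$. The result is
\[
\Xi(E)\le C\sum_rr^{A-B}\big(\kappa E^{-t}+E^{-1}\Xi(E)\big).
\]
For large $E_1$ this proves \eqref{eq:FM} for almost every $E\ge E_1$. The sum $\sum_{x,y}|G(x,y)|^t$ tends to infinity as $E$ approaches an eigenvalue. Hence Fatou's lemma shows first that any given $E\ge E_1$ is almost surely not an eigenvalue, and then that \eqref{eq:FM} holds at $E$.

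\emph{Proof of \eqref{eq:EC}.} Let $H\psi=\lambda\psi$, and suppose that $\psi$ has a peak at $(c,r)$. Then $[\psi]_c\le Cr^Am(\psi)$ by \eqref{eq:norms}. For $y\in S$ this gives $|\psi(y)|\le Cr^Am(\psi)$. For $y\notin S$ we use \eqref{eq:res} with the configurations exchanged, and apply $(\hat H-\lambda)^{-1}$:
\[
|\psi(y)|\le Cr^Am(\psi)\sum_{z\in\hat\omega}\jb{z-c}^{-s}|(\hat H-\lambda)^{-1}(y,z)| .
\]
Therefore $\sum_y\jb{y-c}^\gamma|\psi(y)|^t\le Cr^Am(\psi)^tg_{c,r}(\lambda)$, where
\[
g_{c,r}(E)=1+\sum_{y,z\in\hat\omega}\jb{y-c}^\gamma\jb{z-c}^{-st}|(\hat H-E)^{-1}(y,z)|^t ,
\]
and $g_{c,r}=\infty$ on the spectrum of $\hat H$. By \eqref{eq:FM}, $\EE g_{c,r}(E)\le C$ for $E\ge E_1$. For each $y$ apply Lemma~\ref{lem:peaks} with $p=2-t$ and $z=y$. This yields
\[
\sum_{x,y}\jb{x-y}^\gamma|\psi(x)|^{2-t}|\psi(y)|^t\le C\sum_{c,r}r^A\pi_{c,r}\,m_{c,r}(\psi)^2g_{c,r}(\lambda).
\]
By symmetrization and the inequality of arithmetic and geometric means, the left side dominates $\sum_{x,y}\jb{x-y}^\gamma|\psi(x)\psi(y)|$. Now sum over $\lambda_j\in I$. Proposition~\ref{prop:av}(b), the independence of $\hat\omega$ and $\omega\cap Q_{8r}$, and the third bound in \eqref{eq:pi} give \eqref{eq:EC}.

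\emph{Proof of \eqref{eq:RP}.} We need Lemma~\ref{lem:peaks} without the weights $\jb\cdot^\gamma$; it follows by dividing by $|z|^\gamma$ and letting $z\to\infty$. With $p=2$ it gives
\[
1\le C\sum_{c,r}\pi_{c,r}\,m_{c,r}(\psi_j)^2 .
\]
Fix $R$ and $\eta\le1$. We single out three classes of terms, and bound their expected sum over $\lambda_j\in I$ in units of $\kappa^2|\Lambda|\int_IdE/E$.
\begin{itemize}
\item Terms with $r>R$ contribute at most $C/R$, by Proposition~\ref{prop:av}(b) and \eqref{eq:pi}.
\item Terms with $r\le R$ for which two points of $Q(c,8r)$ are at distance less than $\eta$ contribute at most $C_R\eta^d$, for the same reason.
\item Terms with $r\le R$ and $m_{c,r}(\psi_j)<\eta$ add up to at most $C_R\eta\|\psi_j\|_1\le C_R\eta\|\psi_j\|_1^2$. They contribute at most $C_R\eta$, by \eqref{eq:EC}.
\end{itemize}
Suppose that $\psi_j$ has a term in none of these classes. By \eqref{eq:speed},
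\[
\Big|\sum_y\chi(y)\,(y-c)\cdot F_y(\psi_j)\Big|\ge\tfrac12sE_1\eta^2 .
\]
The sum has at most $R^d$ nonzero terms. For each of them $|y-c|\le4R$, and $V_y\le R^d\eta^{-s}+C$ by \eqref{eq:far}. So $\psi_j$ has a $\delta$-regular point for all $\delta\le\delta(R,\eta)$. Choosing $R$ large and then $\eta$ small proves \eqref{eq:RP}.
\end{proof}

\subsection{Completion of the proof}

Let the intensity be one and let $I\subset(E,2E]$ with $E\ge E_0$. Dilate by $a=(E/E_0)^{1/s}\ge1$. The new intensity and volume satisfy $\kappa^2|\Lambda|=n(E_0/E)^\alpha$, so \eqref{eq:EC} gives \eqref{eq:main}. A dyadic decomposition covers general $I$.

For self-adjointness we may assume $\kappa\le\kappa_0$. The rows of $H_\infty$ are almost surely summable. Suppose that $u\in\ell^2(\Pi)$ solves $H_\infty u=\pm iu$ pointwise, and let $\chi=\chi_{0,r}$ with $r\ge r_*(0)$. Taking the imaginary part of $(\chi u,H_\infty u)$ gives
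\[
\|\chi^{1/2}u\|^2\le\sum_{x\ne y}|\chi(x)-\chi(y)|\,|f(x-y)|\,|u(x)u(y)| .
\]
By Lemma~\ref{lem:good}(a) and (b), the pairs inside $Q_{8r}$ contribute at most $C\|u\|^2\sum_{k\ge0}\min(1,2^k/r)2^{k(d-s)}$. The other pairs contribute at most $Cr^{d-s}\|u\|^2$ by Cauchy--Schwarz, because all larger scales are good. Letting $r\to\infty$ gives $u=0$. Thus $H_\infty$ is essentially self-adjoint.

Apply \eqref{eq:main} with $I=\{|E|>E_0\}$. Some unit cube in the middle half of $\Lambda$ contributes at most $C$ to the expected sum over $x$. Translate it to $[0,1)^d$. The translated cubes $\Lambda$ exhaust $\R^d$. The matrices $H_\Lambda$, extended by zero, converge to $H_\infty$ on a core, hence in the strong resolvent sense. For continuous $g$ with compact support in $I$ and $|g|\le1$ we get
\[
|g(H_\infty)(x,y)|\le\liminf_{\Lambda}\sum_{\lambda_j\in I}|\psi_j(x)\psi_j(y)| .
\]
These functions determine the total variation of a measure on the open set $I$, so the bound holds for all $g$ in \eqref{eq:dyn}. Fatou's lemma proves \eqref{eq:dyn}.

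By \eqref{eq:dyn} and stationarity, almost surely every orbit $\{e^{i\tau H_\infty}\one_I(H_\infty)e_x:\tau\in\R\}$ is dominated by a summable sequence, and is therefore precompact. By the RAGE theorem \cite[Chapter 2]{AW}, a vector with precompact orbit lies in the pure point subspace. \qed

\section{Proof of Theorem \ref{thm:poi}}\label{sec:poi}

Fix any $\gamma\in(0,s-d)$ and an energy $E>E_0$. Put $\nu=\kappa^2|\Lambda|$ and
\[
\xi=\sum_j\delta_{a_j},\qquad a_j=\nu(\lambda_j-E).
\]
Part (i) is the case $\kappa=1$. For part (ii) we dilate by $(E_n/E)^{1/s}$. Then $\kappa=(E/E_n)^\alpha\to0$ and $\nu=\kappa n\to\infty$, and the claim is that $\xi$ converges to a Poisson process of intensity $\rho=\frac12\alpha vE^{-1-\alpha}$. In both cases \eqref{eq:EC} gives $\EE\xi(J)\le C|J|$ for bounded intervals $J$ and large $n$. In particular $\xi(J)$ and $\|G\|/\nu$ are tight.

\subsection{Reduction to the insertion of one point}

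We verify an approximate Mecke identity for $\xi$, as in the Chen--Stein method \cite{Chen}. Let $\theta,\varphi\ge0$ be continuous with compact support, and put $\Psi(\xi)=\exp(-\int\varphi\,d\xi)$. It suffices to prove
\begin{equation}\label{eq:goal}
\EE\sum_j\theta(a_j)\Psi(\xi-\delta_{a_j})-\rho\Big(\int\theta\Big)\EE\Psi(\xi)\longrightarrow0 .
\end{equation}
Indeed, put $\mathcal L(z)=\EE\exp(-z\int\varphi\,d\xi)$ for $z\in[0,1]$, and apply \eqref{eq:goal} to the pair $(\varphi e^{-z\varphi},z\varphi)$. This gives
\[
\mathcal L'(z)=-\rho\,\mathcal L(z)\int\varphi e^{-z\varphi}+o(1),
\]
with an error bounded uniformly in $z$. Hence $\mathcal L(1)\to\exp(-\rho\int(1-e^{-\varphi}))$, which is the Laplace functional of the Poisson process. The case $\varphi=0$ of \eqref{eq:goal} gives convergence of the intensity measures.

We assign each eigenvalue to the regular points of its eigenvector. Fix $\delta>0$ and let $\iota(x)=\min(x_+,1)$. For a unit vector $\psi$ put
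\[
\sigma_y(\psi)=\iota(2-\delta V_y)\,\iota\big(2|F_y(\psi)|/\delta-1\big),\qquad
w_y(\psi)=\frac{\sigma_y(\psi)}{\max(1,\sum_z\sigma_z(\psi))}.
\]
Then $\sum_yw_y(\psi)\le1$, with equality if $\psi$ has a $\delta$-regular point. Let $\ell_y$ be the distance from $y$ to the other points. We have $\ell_y^{-s}\le V_y$ and $|F_y(\psi)|\le C|\psi(y)|V_y/\ell_y$. Therefore
\begin{equation}\label{eq:sigma}
\sigma_y(\psi)>0\quad\Longrightarrow\quad|\psi(y)|\ge c_\delta\quad\text{and}\quad c_\delta\le\ell_y\le R_\delta ,
\end{equation}
for positive constants $c_\delta,R_\delta$. Thus at most $C_\delta$ of the $\sigma_z$ are nonzero, and $w_y$ is Lipschitz in $\psi\in\ell^2$ with constant $C_\delta$.

A superscript $y$ refers to the configuration $\omega\cup\{y\}$. Define
\[
X(y,\omega)=\nu\sum_jw_y(\psi_j^y)\,\theta(a_j^y)\,\Psi(\xi^y-\delta_{a_j^y}).
\]
The Mecke formula and \eqref{eq:RP} give
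\begin{equation}\label{eq:mecke}
0\le\EE\sum_j\theta(a_j)\Psi(\xi-\delta_{a_j})-\frac\kappa\nu\,\EE\int_\Lambda X(y,\omega)\,dy\le C\epsilon(\delta).
\end{equation}

\begin{lemma}\label{lem:one}
For every finite configuration $\omega$, unit cube $\Delta$ and bounded interval $J$,
\[
\nu\int_\Delta\#\{j:\sigma_y(\psi_j^y)>0,\ a_j^y\in J\}\,dy\le C_\delta|J| .
\]
In particular $\int_\Delta X(y,\omega)\,dy\le C_\delta$.
\end{lemma}

\begin{proof}
Since $\sum_j\psi_j^y(y)^2=1$, the integrand is at most $c_\delta^{-2}$. Divide $\Delta$ into cubes of side at most $c_\delta/2$. Consider one that contains a point $y_0$ at which the integrand is nonzero. On this cube $|y-z|\ge|y_0-z|/2$ for all $z\in\omega$, so the second derivatives of $H^y$ in $y$ have norm at most $C_\delta$. The first derivatives have rank at most two.

Let $a$ be the midpoint of $J$. On each line parallel to an axis, apply Lemma~\ref{lem:cross} to $H^y-E-a/\nu$, with the $\ell^2$ norm, $\beta=\delta/2$ and error $|J|/\nu$. Whenever $\sigma_y>0$, some coordinate of $F_y$ exceeds $\delta/2$ in absolute value. Fubini's theorem finishes the proof.
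\end{proof}

\subsection{The effect of an insertion}

Let $\omega$ be a configuration with resolvent $G$, and let $y\notin\omega$. Put
\begin{equation}\label{eq:cav}
b=(f(y-z))_{z\in\omega},\qquad u=e_y-Gb,\qquad\bar u=u/\|u\|,\qquad D(y)=-E-(b,Gb).
\end{equation}
Differentiation gives $\nabla D=F_y(u)=\|u\|^2F_y(\bar u)$. For $D\ne0$ the Schur complement formula reads
\begin{equation}\label{eq:schur}
(H^y-E)^{-1}=(0\oplus G)+uu^{\mathsf T}/D .
\end{equation}
We extend matrices by zero and use the norm $\|G\|_\sharp=\sum_{x,z}\jb x^{-s}|G(x,z)|$. Fix a compact interval $J_0$ whose interior contains the supports of $\theta$ and $\varphi$.

\begin{lemma}\label{lem:ins}
Let $\omega_n$ be deterministic finite configurations with resolvents $G_n$, let $\nu=\nu_n\to\infty$, and let $\xi_n$ be the corresponding point measures. Let $\omega_\infty$ be a configuration with $\sum_{x\in\omega_\infty}\jb x^{-s}<\infty$, and let $G_\infty$ be a matrix indexed by it. Assume that
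\[
\sum_{x\in\omega_n\triangle\omega_\infty}\jb x^{-s}\to0,\qquad\|G_n-G_\infty\|_\sharp\to0,\qquad\|G_n\|=O(\nu),\qquad\xi_n(J_0)=O(1).
\]
Define $u,\bar u,D$ from $(\omega_\infty,G_\infty)$ by \eqref{eq:cav}. Then, for continuous $\zeta$ with compact support in $\R^d$,
\[
\int\zeta(y)X(y,\omega_n)\,dy-\Psi(\xi_n)\,Y\int\theta\to0,\qquad
Y=\int_{\{D=0\}}\zeta(y)\,w_y(\bar u)\,\frac{\|u\|^2}{\|\nabla D\|}\,d\mathcal H^{d-1}(y).
\]
The integrand in $Y$ is taken to be zero where $w_y(\bar u)=0$.
\end{lemma}

\begin{proof}
For large $n$ the configurations agree on any given ball. By \eqref{eq:sigma} we may confine $y$ to a compact set at distance at least $c_\delta/2$ from them. All estimates below are uniform on this set. There $b(z)$ and its first two derivatives in $y$ are $O(\jb z^{-s})$. Hence $u_n\to u$ in $\ell^1$ and $D_n\to D$ in $C^2$. Also $w_y(\bar u_n)$ converges to the continuous function $w_y(\bar u)$.

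Put $\Gamma=\nu^{-1}(0\oplus G_n)$. We claim that $\|\Gamma\bar u_n\|\to0$. Split $\bar u_n$ into its restriction to a large fixed ball and the rest. The matrix $0\oplus G_n$ maps the first part to a bounded vector. The second part is uniformly small, and $\|\Gamma\|=O(1)$. This proves the claim.

Let $P$ be the projection on $\bar u_n$, and put $\hat a=\nu D_n/\|u_n\|^2$. By \eqref{eq:schur} and the claim,
\[
\nu^{-1}(H^y-E)^{-1}=(1-P)\Gamma(1-P)+P/\hat a+o(1),\qquad\Gamma=(1-P)\Gamma(1-P)+o(1)
\]
in the spectral norm. Weyl's inequality shows that, in any bounded window, the atoms of $\xi^y$ agree with those of $\xi_n+\delta_{\hat a}$ up to $o(1)$. If in addition $\hat a$ is bounded and stays away from the atoms of $\xi_n$, then $1/\hat a$ is separated from the spectrum of $\Gamma$. The eigenvector of the atom matched with $\hat a$ is then $\pm\bar u_n+o(1)$. These conclusions also hold when $D_n=0$: give $y$ a nonzero diagonal entry and let it tend to zero.

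For small $\eta>0$ put $\theta_n(a)=\theta(a)\,\iota(\operatorname{dist}(a,\operatorname{supp}\xi_n)/\eta-1)$. These functions are equicontinuous. They differ from $\theta$ only on $O(1)$ intervals of length $4\eta$. By Lemma~\ref{lem:one}, replacing $\theta$ by $\theta_n$ changes $\int\zeta X$ by $O(\eta)$. The previous paragraph gives
\[
\sum_jw_y(\psi_j^y)\,\theta_n(a_j^y)\,\Psi(\xi^y-\delta_{a_j^y})=w_y(\bar u_n)\,\theta_n(\hat a)\,\Psi(\xi_n)+o(1).
\]
The left side vanishes outside a set of measure $O(1/\nu)$, by Lemma~\ref{lem:one}. So does the main term on the right: where it is nonzero, $|D_n|\le C/\nu$ and $|\nabla D_n|\ge\delta/2$, and $D_n$ is bounded in $C^2$. The error therefore remains $o(1)$ after multiplication by $\nu$ and integration.

Finally, cover the compact set $\{|\nabla D|\ge\delta/4\}$ by finitely many small cubes in each of which one partial derivative of $D$ stays away from zero. In each cube use $D_n$ as a coordinate and rescale it by $\nu$. With a partition of unity, uniform convergence and equicontinuity, we get
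\[
\nu\int\zeta(y)\,w_y(\bar u_n)\,\theta_n\big(\nu D_n/\|u_n\|^2\big)\,dy-Y\int\theta_n\to0 .
\]
Letting $\eta\to0$ completes the proof.
\end{proof}

\subsection{Case: fixed energy}

Here $\kappa=1$ and $\nu=n$.

\begin{lemma}\label{lem:conv}
There is a translation covariant matrix $G_\infty$ on $\Pi$ such that $\|G_\Lambda-G_\infty\|_\sharp\to0$ in probability as $\operatorname{dist}(0,\Lambda^c)\to\infty$. It satisfies $\EE\|G_\infty\|_\sharp^t\le CE^{-t}$.
\end{lemma}

\begin{proof}
By a fixed dilation we may use Lemma~\ref{lem:good}. Fix $x,z\in\Pi$. Let $r$ be good at $0$ for $\Pi$, with $x,z\in Q_r$, and let $\Lambda,\Lambda'\supset Q_{8r}$. The vectors $g=G_\Lambda e_x$ and $g'=G_{\Lambda'}e_z$ satisfy $\chi(H_\infty-E)g=e_x$ and $\chi(H_\infty-E)g'=e_z$. By Lemma~\ref{lem:good}(a) and $s>1$, the entries of $[H_\infty,\chi]$ are $O(1/r)$. Hence
\[
|G_\Lambda(x,z)-G_{\Lambda'}(x,z)|=|(g',[H_\infty,\chi]g)|\le Cr^{-1}\|g\|_1\|g'\|_1 .
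\]
The two $\ell^1$ norms are tight by \eqref{eq:FM}, so each entry is Cauchy in probability. By \eqref{eq:FM} again, the part of $\|G_\Lambda\|_\sharp$ coming from $|x|+|z|>R$ has a $t$th moment that tends to zero as $R\to\infty$, uniformly in $\Lambda$. This proves convergence. The limit does not depend on the sequence of cubes, so it is covariant. The moment bound follows from \eqref{eq:FM} and Fatou's lemma.
\end{proof}

Choose $\zeta\ge0$ with $\int\zeta=1$. For $q\in\R^d$ let $Y_\delta(q)$ be the quantity $Y$ of Lemma~\ref{lem:ins} for $\Pi$, $G_\infty$ and $\zeta(\cdot-q)$. As a covariant function of $\Pi$, this field is stationary and ergodic.

Let $\operatorname{dist}(q_n,\Lambda^c)\to\infty$, and translate $q_n$ to the origin. Every subsequence has a further subsequence along which the convergence in Lemma~\ref{lem:conv} is almost sure. We apply Lemma~\ref{lem:ins} along those indices for which $\|G\|/n+\xi(J_0)\le T$, and then let $T\to\infty$, using tightness. This shows that
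\[
\int\zeta(y-q_n)X(y,\omega)\,dy-\Psi(\xi)\,Y_\delta(q_n)\int\theta\to0
\]
in probability. The first term is bounded by Lemma~\ref{lem:one}. The case $\varphi=0$ then shows that $Y_\delta$ is bounded, so the convergence holds in $L^1$.

Now average over $q\in\Lambda$. A boundary layer of volume $o(n)$ is negligible by Lemma~\ref{lem:one}. The mean ergodic theorem gives
\[
\frac1n\,\EE\int_\Lambda X(y,\omega)\,dy=\rho_\delta\Big(\int\theta\Big)\EE\Psi(\xi)+o(1),\qquad\rho_\delta=\EE Y_\delta(0).
\]
Compare this with \eqref{eq:mecke} for $\varphi=0$. It follows that $\rho_\delta$ has a finite limit $\rho=\rho(E)$ as $\delta\to0$, and that $\rho\ge\rho_\delta$ for every $\delta$. For general $\varphi$, \eqref{eq:mecke} then gives \eqref{eq:goal}.

It remains to prove that $\rho>0$, after increasing $E_0$ if necessary. Consider the event that some $z\in\Pi\cap[0,1)^d$ has no other point within distance $3$, and that $\|G_\infty\|_\sharp\le T/E$. By Lemma~\ref{lem:conv} it has positive probability for a large $T$ that does not depend on $E$. On this event the resolvent equation at $z$ gives $E\,G_\infty(z,z)=-1+O(1/E)$.

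Choose $x_0$ with $|x_0|=1$ and $f(x_0)\ne0$. Put $y=z+\ell x_0$ and $p=|f(\ell x_0)|$. For $p\in[E/2,2E]$ and large $E$, \eqref{eq:cav} gives
\[
D(y)=-E+p^2/E+O(1),\qquad\ell\,\partial_\ell D(y)=-2sp^2/E+O(1).
\]
So $D$ has a zero at which $\nabla D\ne0$. For small $\delta$ we have $w_y(\bar u)>0$ near this zero. Thus, for some $\delta$, $\int Y_\delta(q)\,dq>0$ with positive probability. By stationarity $\rho\ge\rho_\delta>0$. This proves (i).

\subsection{Case: diverging energy}

Now $\kappa\to0$ and $\nu\to\infty$. By \eqref{eq:sigma}, $X(y,\omega)=0$ unless $y$ is within $R_\delta$ of a point of $\omega$. Let $\zeta:\R^d\to[0,1]$ be continuous, equal to one for $|y|\le R_\delta$ and to zero for $|y|\ge2R_\delta$. The expected number of points within $4R_\delta$ of another point or of $\Lambda^c$ is $o(\kappa|\Lambda|)$. By Lemma~\ref{lem:one},
\begin{equation}\label{eq:palm}
\frac\kappa\nu\,\EE\int_\Lambda X(y,\omega)\,dy=\EE^\circ\int\zeta(y-z)X(y,\omega)\,dy+o(1),\qquad
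\EE^\circ[\,\cdot\,]=\frac1{\kappa|\Lambda|}\,\EE\sum_{z\in\omega}[\,\cdot\,].
\end{equation}
Under $\EE^\circ$ the point $z$ is uniform and $\omega\setminus\{z\}$ is an independent Poisson process. The law of $\omega$ has density $|\omega|/(\kappa|\Lambda|)$ with respect to its original law, and this density tends to one in $L^1$. So $\|G\|/\nu$ and $\xi(J_0)$ remain tight, and $\EE^\circ\Psi(\xi)=\EE\Psi(\xi)+o(1)$.

We identify the limit seen from $z$. Choose $t'\in(d/s,t)$ and put $K=\sum_{x\ne z}\jb{x-z}^{-st'}$. All moments of $K$ tend to zero. Exchanging the roles of $x$ and $z$, and using H\"older's inequality with \eqref{eq:FM}, we find
\[
\EE^\circ\Big(\sum_{x\ne z}\jb{x-z}^{-s}\|Ge_x\|_1\Big)^{t'}\le\EE^\circ\big[K\|Ge_z\|_1^{t'}\big]\to0 .
\]
By \eqref{eq:FM}, the sum $\sum_x\jb{x-z}^\gamma|G(x,z)|^t$ is tight, while the distance from $z$ to the other points tends to infinity in probability. Hence $\sum_{x\ne z}|G(x,z)|\to0$ in probability. The resolvent equation at $z$ then gives $G(z,z)\to-1/E$.

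After translation by $z$, the hypotheses of Lemma~\ref{lem:ins} thus hold in probability, with the deterministic limit $\omega_\infty=\{0\}$ and $G_\infty=-1/E$. The lemma holds for every deterministic sequence with this limit, so its conclusion holds in probability. By Lemma~\ref{lem:one} it holds in $L^1$.

For this limit, $D(y)=-E+f(y)^2/E$. On $\{D=0\}=\{|f|=E\}$ we have $\|u\|^2=2$ and $\|\nabla D\|=2\|\nabla f\|$, which is nonzero by Euler's identity. Also $\sigma_y=\sigma_0$, so $w_y(\bar u)$ increases to $1/2$ as $\delta\downarrow0$, and $\zeta=1$ wherever $w_y(\bar u)>0$. By monotone convergence and the coarea formula,
\[
\lim_{\delta\to0}Y=\frac12\int_{\{|f|=E\}}\frac{d\mathcal H^{d-1}}{\|\nabla f\|}
=-\frac12\,\frac d{dE}\mathrm{Leb}\{|f|>E\}=\frac12\alpha vE^{-1-\alpha}.
\]
Together with \eqref{eq:mecke} and \eqref{eq:palm}, this proves \eqref{eq:goal} and hence (ii). \qed

\end{document}
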